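\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\def\B{\mathbb{B}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\sH{\mathscr{H}}
\def\mf{\mathfrak{f}}
\def\mm{\mathfrak{m}}
\def\an{\mathrm{an}}
\def\e{\epsilon}
\def\om{\omega}
\def\id{\mathsf{e}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\supp}{supp}

\title[Lyapunov exponents and degenerations]{Lyapunov exponents and dynamical degenerations in any dimension}
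\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach non-Archimedean limits to any degenerating sequence of endomorphisms of $\P^N_\C$, and prove that the equilibrium measure and each of the $N$ Lyapunov exponents converge in the associated hybrid space. The same proof shows that the individual Lyapunov exponents are continuous functions on the space of complex endomorphisms. It applies to all rational cocycles, with no assumption of irreducibility or hyperbolicity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper describes how each Lyapunov exponent of an endomorphism of the complex projective space behaves along an arbitrary sequence of maps, degenerating or not.

\medskip
\noindent\emph{The moduli space of endomorphisms.}

Fix integers $N\ge1$ and $d\ge2$, and let $k$ be a complete valued field of characteristic $0$. An endomorphism $f$ of $\P^N_k$ of degree $d$ is given by a tuple $F=(F_0,\dots,F_N)$ of forms of degree $d$ whose Macaulay resultant $\Res(F)$ is non-zero. We denote by $\End_d(k)$ the set of these maps, and write $|\Res(f)|=|\Res(F)|$ when the largest coefficient of $F$ has norm $1$.

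Over $\C$, put $C_d=e\sup|\Res|$ and $\varrho(f)=\log(C_d/|\Res(f)|)\ge1$. This is a proper function on $\End_d(\C)$. For a conjugacy class $\mf$, let $\varrho(\mf)$ be the infimum of $\varrho$ on $\mf$. A sequence of classes $\mf_n$ is \emph{degenerating} if it eventually leaves every compact subset of $\End_d(\C)/\PGL_{N+1}(\C)$. In that case $\varrho(\mf_n)\to\infty$.

\medskip
\noindent\emph{Equilibrium measures and Lyapunov exponents.}

Every $f\in\End_d(k)$ has an invariant equilibrium measure $\mu_f$ on $\P^{N,\an}_k$. Over $\C$ it is the measure of maximal entropy~\cite{DS10}. Over a non-Archimedean field it is the limit of $d^{-Nj}(f^j)^*\delta_{x_g}$, where $x_g$ is the Gauss point~\cite{CL06}. For an invertible matrix $\Phi$ of rational functions on $\P^N_k$, set
\[
\Phi^{(m)}=(\Phi\circ f^{m-1})\cdots(\Phi\circ f)\,\Phi,
\qquad
L(f,\Phi)=\lim_{m\to\infty}\frac1m\int\log\|\Phi^{(m)}\|\,d\mu_f .
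\]
Let $Df$ be the Jacobian matrix of $f$ in the chart $\{z_0\ne0\}$. The Lyapunov exponents $\chi_1(f),\dots,\chi_N(f)$ are defined by
\[
\chi_1(f)+\dots+\chi_i(f)=L(f,\wedge^iDf).
\]
Over $\C$ these are the usual exponents (see~\eqref{eq:FS} below), and Briend and Duval~\cite{BD99} proved that $\chi_1\ge\dots\ge\chi_N\ge\frac12\log d$.

The sum of all exponents is the integral of a single function, and it is H\"older continuous on $\End_d(\C)$, see~\cite{DS10}. The partial sums are plurisubharmonic by a theorem of Pham~\cite{Ph05}, hence upper semicontinuous. The difficulty is lower semicontinuity, which can fail for H\"older cocycles over a shift~\cite{BV17}.

\medskip
\noindent\emph{Degeneration of a sequence of endomorphisms.}

Given $\e\in(0,1]^\N$, consider the Banach ring
\[
A^\e=\Big\{a\in\C^\N\ \Big|\ \sup_n|a_n|^{\e_n}<\infty\Big\}.
\]
Its Berkovich spectrum is the space $\beta\N$ of ultrafilters on $\N$, and we write $\sH(\om)$ for the residue field at $\om$. Building on work of Luo~\cite{Lu22}, Favre and Gong~\cite{FG25} showed that a degenerating sequence of rational maps of $\P^1_\C$ defines a single map over such a ring, whose equilibrium measure and Lyapunov exponent vary continuously on $\beta\N$. We extend their theorem to all dimensions and to all exponents.

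\begin{thm}\label{thm:main}
Let $\mf_n$ be a degenerating sequence of conjugacy classes in $\End_d(\C)$. Set $\e_n=\varrho(\mf_n)^{-1}$, and choose $f_n\in\mf_n$ with $\varrho(f_n)\le\varrho(\mf_n)+1$.
\begin{enumerate}
\item The space $\P^{N,\an}_{A^\e}$ is compact, and the fibers of the structure map $\pi\colon\P^{N,\an}_{A^\e}\to\beta\N$ are the spaces $\P^{N,\an}_{\sH(\om)}$. The fibers over $\N$ are copies of $\P^N(\C)$ and their union is dense. The other fibers are non-Archimedean.
\item The maps $f_n$ define an endomorphism $f$ of degree $d$ of $\P^N_{A^\e}$. For $\om\in\beta\N\setminus\N$, the induced map $f_\om\in\End_d(\sH(\om))$ does not have potential good reduction.
\item The measures $\mu_{f_\om}$, $\om\in\beta\N$, form a continuous family on $\P^{N,\an}_{A^\e}$.
\item Each Lyapunov exponent is continuous on $\beta\N$. That is, for every $1\le i\le N$ and every $\om\in\beta\N\setminus\N$,
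\[
\lim_\om\ \e_n\,\chi_i(f_n)=\chi_i(f_\om).
\]
\end{enumerate}
\end{thm}

The last two items are special cases of the next statement, in which $\e_n$ need not tend to $0$.

\begin{thm}\label{thm:cocycle}
Let $\e\in(0,1]^\N$, and let $f$ be an endomorphism of $\P^N_{A^\e}$ given by forms of degree $d$ whose resultant is a unit. Then the family $\mu_{f_\om}$ is continuous.

Let moreover $h$ and the entries of a square matrix $P$ be forms of the same degree over $A^\e$, and suppose that $h\det P$ is non-zero over each field $\sH(\om)$. Then $\om\mapsto L(f_\om,P_\om/h_\om)$ is continuous on $\beta\N$.
\end{thm}

We give three consequences whose statements do not involve ultrafilters.

\begin{cor}\label{cor:cont}
The functions $\chi_1,\dots,\chi_N$ are continuous on $\End_d(\C)$.
\end{cor}

\begin{cor}\label{cor:mero}
Let $(f_t)$ be a holomorphic family in $\End_d(\C)$ over the punctured disk which is meromorphic at $0$, and let $f_{\mathrm{na}}$ be the induced map over $\C((t))$, where $|t|=e^{-1}$. For every $i$, we have
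\[
\chi_i(f_t)=\chi_i(f_{\mathrm{na}})\log|t|^{-1}+o(\log|t|^{-1})\qquad\text{as }t\to0 .
\]
In particular all exponents of $f_{\mathrm{na}}$ are non-negative.
\end{cor}

\begin{cor}\label{cor:unif}
For every $\delta>0$ and every $i$, there is an integer $m$ such that, in the Fubini--Study metric,
\[
0\le\frac1m\int\log\|\wedge^iDf^m\|_{\mathrm{FS}}\,d\mu_f-\big(\chi_1(f)+\dots+\chi_i(f)\big)\le\delta\,\varrho(f)
\]
for all $f\in\End_d(\C)$.
\end{cor}

These results are not effective: we obtain no modulus of continuity, and no bound on $m$ in terms of $\delta$. The error term in Corollary~\ref{cor:mero} can be unbounded, already for $N=1$, by DeMarco and Okuyama~\cite{DO18}. We also do not treat sequences of maps defined over fields other than $\C$.

\medskip
\noindent\emph{Comparison with earlier work.}

For $N=1$, Theorem~\ref{thm:main} is the main result of~\cite{FG25}. Poineau~\cite{Po22} proved the continuity of equilibrium measures on $\P^1$ over a large class of Banach rings, and Okuyama~\cite{Ok26} recently revisited these limits. The construction of~\cite{FG25} has been carried over to other base fields and applied to uniformity problems by Yap, Gong--Yap and Ji--Yap~\cite{Ya25,GY26,JY26}.

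In higher dimension, the closest result is due to Favre~\cite{Fa20}. He proved the convergence of the measures and of the \emph{sum} of the exponents in a meromorphic family. See also Pille-Schneider~\cite{PS22} for more general Monge--Amp\`ere measures, and Ingram, Jaramillo-Martinez and Mello~\cite{IJM22} for an error term for the sum. Our proofs of items (1)--(3) adapt the ideas of these papers. The main point is item (4). To our knowledge it is new for $N\ge2$ even in a meromorphic family, and so is Corollary~\ref{cor:cont}.

For random products of matrices, continuity was proved by Furstenberg--Kifer~\cite{FK83} and Hennion~\cite{He84} under an irreducibility assumption, and without it by Bocker--Viana~\cite{BV17} and Avila--Eskin--Viana~\cite{AEV23}. Backes, Brown and Butler~\cite{BBB18} treated two-dimensional cocycles with invariant holonomies, and Dujardin and Favre~\cite{DF19} degenerations in $\mathrm{SL}(2,\C)$. Our cocycles have singularities, and we do not assume that they admit holonomies.

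\medskip
\noindent\emph{Strategy of the proof.}

We view backward orbits as a random walk. Suppose that the top exponent jumps up in the limit. Arguing as in~\cite{FK83}, we find covectors that grow too slowly under the limit cocycle. We then show that such covectors are accounted for by an \emph{algebraic} quotient of the limit cocycle with a smaller exponent. This step uses the Ohsawa--Takegoshi theorem in the way Demailly~\cite{De92} did in his proof of Siu's theorem, an idea going back to Bombieri~\cite{Bo70}.

Such quotients may exist. We get rid of them by a rational change of frame depending on $n$, which modifies the limit cocycle but does not increase the complex exponents. The frame is chosen so that every non-zero quotient of the new limit has exponent at least that of the old limit. This is an analogue of Ribet's lemma on lattices in Galois representations~\cite{Ri76}, in the form given by Bella\"iche~\cite{Be03}. We reduce it to finite-dimensional algebra by means of Cartier operators, compare~\cite{BB11}.

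\subsection*{Organization of the text}
In \S\ref{sec:ring} we set up the ring $A^\e$ and prove items (1) and (2) of Theorem~\ref{thm:main}. The convergence of measures is proved in \S\ref{sec:meas}. In \S\ref{sec:cocycle} we discuss rational cocycles over $\sH(\om)$. The two main steps are carried out in \S\ref{sec:slow} and \S\ref{sec:lattice}, and they are combined in \S\ref{sec:end}.

\subsection*{Notations}
\begin{itemize}
\item $M=N+1$, $D=d^M$, and $z=(z_0,\dots,z_N)$.
\item $\|\cdot\|$ is the maximum of the norms of the entries of a vector or a matrix, and $\Delta=\{\|z\|\le1\}$.
\item Vectors $s$ are columns and covectors $\xi$ are rows.
\item $K=\sH(\om)$, and $\cO$ is the valuation ring with residue field $K$ of \S\ref{sec:res}.
\item $\Lambda u(z)=D^{-1}\sum_{F(y)=z}u(y)$. Preimages are always counted with multiplicity.
\end{itemize}

\section{Endomorphisms over a product Banach ring}\label{sec:ring}

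\subsection{Residue fields}\label{sec:res}
Fix $\e\in(0,1]^\N$. We recall the following facts from~\cite{FG25}. The point of the spectrum of $A^\e$ attached to $\om\in\beta\N$ is the seminorm $\lim_\om|a_n|^{\e_n}$. The map $A^\e\to\sH(\om)$ is onto, and $\sH(\om)$ is algebraically closed and non-trivially valued. This field is non-Archimedean if $\lim_\om\e_n=0$, and is $\C$ with a power of its usual norm otherwise. A real function on $\beta\N$ is continuous if and only if its value at each $\om$ is the $\om$-limit of its values on $\N$.

From now on we fix a non-principal ultrafilter $\om$ and write $K=\sH(\om)$. The ultrapower $\C^\N/\om$ is an algebraically closed field. Let $\cO$ be the image of $A^\e$ in it. If $a\notin\cO$ then $a^{-1}\in\cO$, so $\cO$ is a valuation ring. Its maximal ideal is $\mm=\{\lim_\om|a_n|^{\e_n}=0\}$, and $\cO/\mm=K$.

A polynomial $P$ over $\cO$ is represented by complex polynomials $P_n$ of bounded degree, and we write $\bar P$ for its reduction over $K$. An algebraic identity over $\cO$ holds at level $n$ for $\om$-almost all $n$. We ignore the other values of $n$.

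\subsection{Homogeneous lifts}
Let $F=(F_n)$ be a tuple of $M$ forms of degree $d$ over $A^\e$ whose resultant is a unit. We also write $F$ for its images over $\cO$ and $K$. For large $l$, each $\Res(F)z_j^l$ is a combination of $F_0,\dots,F_N$ whose coefficients are universal integral polynomials. Hence there is a constant $c$ such that
\begin{equation}\label{eq:lift}
\e_n\,\big|\log\|F_n(z)\|-d\log\|z\|\big|\le c\qquad\text{for all $n$ and all }z\ne0 .
\end{equation}

\begin{lemma}\label{lem:free}
There are monomials $b_1,\dots,b_D$ such that every $h\in\cO[z]$ can be written uniquely as $h=\sum_ib_i\,(h_i\circ F)$ with $h_i\in\cO[z]$, and then $\deg h_i\le(\deg h)/d$. The same holds over $K$.

For $x\in\cO^M$, the $D$ preimages of $x_n$ under $F_n$, listed in any order, define points of $\cO^M$ whose reductions list the preimages of $\bar x$.
\end{lemma}

\begin{proof}
Over $K$ the forms $F_j$ are a homogeneous system of parameters, so $K[z]$ is a free graded $K[F]$-module of rank $D$ with a monomial basis $(b_i)$. In each degree, $(h_i)\mapsto\sum b_i(h_i\circ F)$ is then a map between finite free $\cO$-modules which is invertible modulo $\mm$, hence invertible.

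The preimages $y$ of $x$ lie in $\cO^M$ by~\eqref{eq:lift}. For any linear form $l$, the product $\prod_y(T-l(y))$ is the characteristic polynomial of the multiplication by $l$ on the free module $\cO[z]/(F-x)$. Its formation commutes with reduction, and the last claim follows.
\end{proof}

\subsection{The limit endomorphism}

\begin{proof}[Proof of Theorem~\ref{thm:main} (1) and (2)]
The space $\P^{N,\an}_{A^\e}$ is the union of $N+1$ closed unit polydisks, each of which is the spectrum of a Banach ring, so it is compact. The description of the fibers follows from \S\ref{sec:res}, because $\e_n\to0$. The $K$-points are dense in $\pi^{-1}(\om)$, and each of them is the $\om$-limit of a sequence of points in the fibers $\pi^{-1}(n)$. This proves (1).

Choose lifts $F_n$ whose largest coefficient has norm $1$. Then $|\Res(F_n)|^{\e_n}$ tends to $e^{-1}$, so $F=(F_n)$ has coefficients in $A^\e$ and its resultant is a unit. Any $g\in\GL_M(K)$ lifts to $\GL_M(\cO)$, and
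\[
|\Res(gf_\om g^{-1})|=\lim_\om|\Res(g_nf_ng_n^{-1})|^{\e_n}\le\lim_\om\big(C_d\,e^{-\varrho(\mf_n)}\big)^{\e_n}=e^{-1}.
\]
A map has good reduction exactly when $|\Res|=1$, so no conjugate of $f_\om$ has good reduction.
\end{proof}

\section{Convergence of measures}\label{sec:meas}

\subsection{Uniform estimates}
It is convenient to work on $\C^M$. Set $G_n=\lim_jd^{-j}\log\|F_n^j\|$ and $\mu_n=(dd^c\max\{G_n,0\})^M$. This is an $F_n$-invariant probability measure supported on $\{G_n=0\}$. It satisfies $F_n^*\mu_n=D\mu_n$ and projects to $\mu_{f_n}$, see~\cite{BJ00,DS10}. By~\eqref{eq:lift}, we have
\begin{equation}\label{eq:green}
\e_n\,\big|G_n-\log\|z\|\big|\le c .
\end{equation}

We say that a plurisubharmonic (psh) function $u\not\equiv-\infty$ on $\C^M$ has \emph{order} $\kappa$ if $u\le\kappa\log^+\|z\|+O(1)$. The maximum principle then gives
\begin{equation}\label{eq:growth}
u\le\sup_\Delta u+\kappa\log^+\|z\| .
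\end{equation}
The function $\Lambda u$ is psh of order $\kappa/d$, and $\int\Lambda u\,d\mu_n=\int u\,d\mu_n$.

\begin{lemma}\label{lem:CLN}
There is a constant $c_0$ such that for all $n$ and all $u$ of order $\kappa$,
\[
\e_n\int\big|u-\sup_\Delta u\big|\,d\mu_n\le c_0\kappa .
\]
\end{lemma}

\begin{proof}
This is the Chern--Levine--Nirenberg inequality. Put $\rho=\frac12\log(1+\sum|z_j|^2)$, and let $\alpha=dd^c\rho$ be the Fubini--Study form on $\P^M$. The function $v=u-\kappa\rho-\sup(u-\kappa\rho)$ is $\kappa\alpha$-psh on $\P^M$ with maximum $0$, so $\int|v|\,\alpha^M=O(\kappa)$. The function $g=\max\{G_n,0\}-\rho$ is $\alpha$-psh, it is $O(1/\e_n)$ by~\eqref{eq:green}, and $\mu_n=(\alpha+dd^cg)^M$. Integration by parts gives
\[
\Big|\int v\,(\mu_n-\alpha^M)\Big|=\Big|\sum_{j=0}^{M-1}\int g\,dd^cv\wedge\alpha^j\wedge(\alpha+dd^cg)^{M-1-j}\Big|\le2M\kappa\sup|g| .
\]
Finally $\sup(u-\kappa\rho)=\sup_\Delta u+O(\kappa)$ by~\eqref{eq:growth}, and $\rho=O(1/\e_n)$ on $\supp\mu_n$.
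\end{proof}

\subsection{Integrals of logarithms}
For a non-zero tuple $Q$ of polynomials over $K$, set
\[
I_j(Q)=\sup_{z\in K^M,\ \|z\|\le1}\Lambda^j\log\|Q\|(z).
\]
This number is finite, since the image of $\{Q=0\}$ under $F^j$ is not Zariski dense. Limits of this kind appear in Ingram's work on heights of divisors~\cite{In22}.

\begin{prop}\label{prop:int}
The limit $I(Q)=\lim_jI_j(Q)$ exists and is finite. If $P$ is a tuple over $\cO$ with $\bar P\ne0$, then the functions $u_n=\e_n\log\|P_n\|$ satisfy
\[
\lim_\om\int u_n\,d\mu_n=I(\bar P)\qquad\text{and}\qquad\lim_{T\to\infty}\lim_\om\int(|u_n|-T)^+\,d\mu_n=0 .
\]
\end{prop}

\begin{proof}
We first check that $\lim_\om\sup_\Delta\Lambda^ju_n=I_j(\bar P)$. For the upper bound, apply Lemma~\ref{lem:free} to points where the suprema are attained. For the lower bound, lift a point of the unit polydisk of $K^M$ to a sequence $x_n$. Then $\lim_\om\e_n\log^+\|x_n\|=0$, and we use Lemma~\ref{lem:free} and~\eqref{eq:growth}.

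If $P$ has degree at most $\kappa$, Lemma~\ref{lem:CLN} applied to $\Lambda^j\log\|P_n\|$ now yields
\[
\Big|\lim_\om\int u_n\,d\mu_n-I_j(\bar P)\Big|\le c_0\kappa d^{-j}.
\]
This proves everything but the last formula.

The $u_n$ are uniformly bounded above on $\supp\mu_n$. If the last formula fails, there is thus $\delta>0$ such that $\lim_\om\int(-T-u_n)^+d\mu_n>\delta$ for all $T$. Let $T_n$ be the largest integer $T\le n$ with $\int(-T-u_n)^+d\mu_n\ge\delta$. Then $\lim_\om T_n=\infty$, so $t=(e^{-T_n/\e_n})$ lies in $\mm$. The tuples $(P,t)$ and $(P,0)$ have the same reduction, but their integrals differ by at least $\delta$. This contradicts the first formula.
\end{proof}

Since $I(hQ)=I(h)+I(Q)$, the rule $I(Q/h)=I(Q)-I(h)$ extends $I$ to non-zero tuples of rational functions.

\subsection{Convergence of equilibrium measures}
For a non-zero tuple $Q$ of forms of degree $l$ over $K$, define $\varphi_Q=\log(\|Q(z)\|/\|z\|^l)$ on $\P^{N,\an}_K$. We claim that
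\begin{equation}\label{eq:ident}
\int\varphi_Q\,d\mu_{f_\om}=I(Q)-l\,I(z_0,\dots,z_N).
\end{equation}
When $K$ is Archimedean, this is Proposition~\ref{prop:int} for the constant sequence equal to $F$ over $K$.

Suppose that $K$ is non-Archimedean. The product $\prod_{F^j(y)=z}\sum_it_iQ_i(y)$ is a polynomial in $(t,z)$. By Gauss' lemma, $D^jI_j(Q)$ is the logarithm of its Gauss norm. So $I_j(Q)$ is the average of $\log\|Q\|$ over the preimages under $F^j$ of the Gauss point of the affine space. Projecting to $\P^N$, we get
\[
I_j(Q)-l\,I_j(z_0,\dots,z_N)=d^{-Nj}\int\varphi_Q\,d\big((f_\om^j)^*\delta_{x_g}\big).
\]
If $Q$ has no base point then $\varphi_Q$ is continuous, and~\eqref{eq:ident} follows by letting $j\to\infty$. In general, add the forms $tz_0^l,\dots,tz_N^l$ to $Q$ and let $t\to0$. The left side of~\eqref{eq:ident} converges by monotone convergence, and the right side by the last formula of Proposition~\ref{prop:int}.

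\begin{prop}\label{prop:meas}
We have $\lim_\om\mu_{f_n}=\mu_{f_\om}$ on $\P^{N,\an}_{A^\e}$.
\end{prop}

\begin{proof}
The limit $\mu$ exists by compactness, and is supported on $\pi^{-1}(\om)$. Let $Q$ have no base point, so that $\varphi_Q\ge-T$ for some $T$. Lift $Q$ to $A^\e$ and add the forms $tz_i^l$ with $t=(e^{-T/\e_n})$. The resulting tuple defines a continuous extension of $\varphi_Q$ to $\P^{N,\an}_{A^\e}$. Proposition~\ref{prop:int} and~\eqref{eq:ident} show that $\int\varphi_Q\,d\mu=\int\varphi_Q\,d\mu_{f_\om}$. The rational span of these functions $\varphi_Q$ is stable under maxima, contains non-zero constants and separates points. By the Stone--Weierstrass theorem it is dense, so $\mu=\mu_{f_\om}$.
\end{proof}

\section{Rational cocycles}\label{sec:cocycle}

A \emph{cocycle} is a matrix $\Phi\in\GL_r(K(z))$. We do not assume its entries to be homogeneous, and we define $\Phi^{(m)}$ using $F$. The sequence $I(\Phi^{(m)})+\log r$ is subadditive and is bounded below by $\frac mrI(\det\Phi)+O(1)$. We set
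\begin{equation}\label{eq:L}
L(\Phi)=\lim_m\frac1mI(\Phi^{(m)})=\inf_m\frac1m\big(I(\Phi^{(m)})+\log r\big).
\end{equation}
For a complex matrix $\Phi_n\in\GL_r(\C(z))$, the number $L(\Phi_n)$ is defined in the same way, with $F_n$ and $\int\log\|\cdot\|\,d\mu_n$ in place of $F$ and $I$.

\subsection{Random backward orbits}\label{sec:loeb}
We shall use the Loeb measure~\cite{Lo75}. Given probability spaces $(\Omega_n,\lambda_n)$, this is a probability measure $\lambda$ on the ultraproduct $\Omega$ of the $\Omega_n$. Its $\sigma$-algebra is generated by the ultraproducts of measurable sets $E_n$, and such a set has measure $\lim_\om\lambda_n(E_n)$. If $u_n$ are measurable functions, then $u=\lim_\om u_n$ is measurable and $\int|u|\,d\lambda\le\lim_\om\int|u_n|\,d\lambda_n$. If moreover $\lim_T\lim_\om\int(|u_n|-T)^+d\lambda_n=0$, then $u$ is integrable and $\int u\,d\lambda=\lim_\om\int u_n\,d\lambda_n$.

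Suppose we are given measurable maps $x_n\colon\Omega_n\to\supp\mu_n$ with law $\mu_n$, and measurable self-maps $\tau_{1,n},\dots,\tau_{D,n}$ of $\Omega_n$, such that
\begin{itemize}
\item the points $x_n\circ\tau_{i,n}$ list the preimages of $x_n$ under $F_n$;
\item $\lambda_n-D^{-1}\sum_i(\tau_{i,n})_*\lambda_n$ tends to $0$ in total variation.
\end{itemize}
One example is $\Omega_n=\supp\mu_n$ with a Borel enumeration of the preimages. Another one is used in \S\ref{sec:FK}.

In the limit we obtain a bounded map $x\colon\Omega\to K^M$ and measurable self-maps $\tau_i$ of $\Omega$ with $\lambda=D^{-1}\sum_i(\tau_i)_*\lambda$. The points $x\circ\tau_i$ list the preimages of $x$ by Lemma~\ref{lem:free}. By Proposition~\ref{prop:int}, $\log\|Q(x)\|$ is integrable with mean $I(Q)$ for every non-zero tuple $Q$ of rational functions. In particular a given non-zero polynomial almost surely does not vanish at $x$.

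Pick $p\in\Omega$ with law $\lambda$, and independent uniform indices $i_1,i_2,\dots$ in $\{1,\dots,D\}$. The shift $(p,i_1,i_2,\dots)\mapsto(\tau_{i_1}p,i_2,\dots)$ preserves the product measure. We write $p_m=\tau_{i_m}\cdots\tau_{i_1}p$ and $y_m=x(p_m)$. Given $p$, the sequence $(y_m)$ is a uniformly chosen backward orbit of $x(p)$, and
\[
\Phi^{(m)}(y_m)=\Phi(y_1)\cdots\Phi(y_m).
\]

\begin{lemma}\label{lem:erg}
A shift-invariant function depends almost surely only on $p$. For every cocycle $\Phi$, we have $\frac1m\log\|\Phi^{(m)}(y_m)\|\to L(\Phi)$ almost surely and in $L^1$.
\end{lemma}

\begin{proof}
The first statement is classical. Let $g$ be bounded and invariant, and put $g_0=\E(g\mid p)$. Then $g_0(p_m)=\E(g\mid p,i_1,\dots,i_m)$ converges to $g$ in $L^1$. By stationarity $\E|g_0(p_{m+1})-g_0(p_m)|$ does not depend on $m$, so it vanishes, and $g=g_0(p)$.

For the second statement, write $\Phi$ as a polynomial matrix divided by a polynomial. It suffices to treat each of them, so we may assume that $\Phi$ is polynomial, of degree at most $\kappa$. By Kingman's theorem the limit exists almost surely and in $L^1$, and it is a function of $p$. It is therefore also the $L^1$-limit of the conditional expectations $\frac1m\Lambda^m\log\|\Phi^{(m)}\|(x)$. Lift $\Phi$ to $\cO$. The function $\Lambda^m\log\|\Phi_n^{(m)}\|$ has order $\kappa(1+\dots+d^{m-1})/d^m\le\kappa$. By Lemma~\ref{lem:CLN}, $\Lambda^m\log\|\Phi^{(m)}\|(x)$ is within $c_0\kappa$ of a constant in $L^1$. Hence the limit is constant.
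\end{proof}

\subsection{Invariant subspaces}\label{sec:inv}
A $K(z)$-subspace $U\subset K(z)^r$ is \emph{invariant} if $\Phi U$ is the span of $\{s\circ F\mid s\in U\}$. A change of frame $Q\in\GL_r(K(z))$ replaces $\Phi$ by $(Q\circ F)^{-1}\Phi\,Q$. It changes $I(\Phi^{(m)})$ by a bounded amount, so it does not change $L$. In a frame adapted to an invariant subspace $U$, the cocycle is block upper triangular. We denote the exponents of its diagonal blocks by $L(U)$ and $L(K(z)^r/U)$, and use the same notation for subquotients.

\begin{lemma}\label{lem:max}
We have $L(\Phi)=\max\{L(U),L(K(z)^r/U)\}$.
\end{lemma}

\begin{proof}
Assume $\Phi$ block triangular. Let $\Phi_t$ be obtained by multiplying the off-diagonal block by $t\in K$. For $t\neq0$ this is a constant change of frame, so $mL(\Phi)\le I(\Phi_t^{(m)})+\log r$. Letting $t\to0$ and then $m\to\infty$ gives $L(\Phi)\le L(\Phi_0)$. The reverse inequality is clear, and $L(\Phi_0)$ is the required maximum by Lemma~\ref{lem:erg}.
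\end{proof}

By Lemma~\ref{lem:free}, the $b_i$ form a basis of $K(z)$ over $K(F)$. We may thus define the \emph{Cartier operators} $C_1,\dots,C_D$ of $\Phi$ on $K(z)^r$ by
\begin{equation}\label{eq:cartier}
\Phi s=\sum_{i=1}^Db_i\,(C_is)\circ F .
\end{equation}
They are $K$-linear. If $\Phi$ is polynomial, they preserve $K[z]^r$.

\begin{lemma}\label{lem:cartier}
An invariant subspace is stable under all $C_i$, and the span of a subset which is stable under all $C_i$ is invariant. If $U$ is invariant and $C_is\in U$ for all $i$, then $s\in U$.
\end{lemma}

\begin{proof}
Expanding coefficients in the basis $(b_i)$, we see that the span of $\{u\circ F\mid u\in U\}$ consists of the vectors $\sum b_i(u_i\circ F)$ with all $u_i\in U$. It has the same dimension as $U$. The three claims follow from~\eqref{eq:cartier} and the invertibility of $\Phi$.
\end{proof}

\section{Slow covectors}\label{sec:slow}

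\subsection{Slow covectors satisfy a linear equation}
Fix a ball $\B=\{\|z\|\le b\}$ in $K^M$ which contains the range of the map $x$ of \S\ref{sec:loeb}, and contains all preimages of points of norm at most $b+1$. Such a ball exists by~\eqref{eq:lift}. Since $K$ has characteristic $0$, the polynomial $\det DF$ is non-zero. Choose $c_1$ such that $\jmath=|\det DF|/c_1$ is at most $1$ on $\B$, and fix $\Gamma>\log c_1-I(\det DF)\ge0$. By Lemma~\ref{lem:erg}, almost surely $\prod_{i\le m}\jmath(y_i)\ge e^{-\Gamma m}$ for all large $m$.

Let $\Phi$ be a polynomial cocycle of degree at most $\kappa$, and write $L=L(\Phi)$.

\begin{defi}\label{def:slow}
Let $\theta$ be a real number. A pair $(x,\xi)\in\B\times(K^r\setminus\{0\})$ is \emph{$\theta$-slow} if for every $\delta>0$, the proportion of backward orbits $(y_1,\dots,y_m)$ of $x$ satisfying
\begin{equation}\label{eq:slow}
\|\xi\,\Phi^{(m)}(y_m)\|\le e^{m(\theta+\delta)},\quad
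\|\Phi^{(m)}(y_m)\|\le e^{m(L+\delta)},\quad
\prod_{i=1}^m\jmath(y_i)\ge e^{-\Gamma m}
\end{equation}
tends to $1$ as $m\to\infty$.
\end{defi}

\begin{prop}\label{prop:alg}
If $\theta<L$, then there is a non-zero $s\in K[z]^r$ such that $\xi\,s(x)=0$ for every $\theta$-slow pair $(x,\xi)$.
\end{prop}

Put $\eta=L-\theta>0$ and
\[
V_m(z,\zeta)=D^{-m}\sum_{F^m(y)=z}\log\|\zeta\,\Phi^{(m)}(y)\| .
\]
The proof rests on two ingredients. The first one is proved at the end of this subsection.

\begin{lemma}\label{lem:stab}
There is a constant $\Gamma'>0$ such that for every $\theta$-slow pair $(x,\xi)$,
\[
\sup\big\{V_m(z,\zeta)\ \big|\ \|z-x\|\le e^{-\Gamma'm},\ \|\zeta-\xi\|\le e^{-\eta m}\big\}\le m\theta+o(m).
\]
\end{lemma}

The second one is the extension theorem of Ohsawa and Takegoshi~\cite{OT87}, in the form proved in~\cite{Oh88}, applied to a point.

\begin{thm}\label{thm:OT}
For each $q$ there is a constant $c(q)$ with the following property. If $\psi$ is psh on $\C^q$ and $\psi(w_0)=0$, then there is an entire function $\sigma$ with $\sigma(w_0)=1$ and
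\[
\int_{\C^q}|\sigma(w)|^2e^{-2\psi(w)}(1+|w-w_0|^2)^{-q-1}\,d\mathrm{vol}(w)\le c(q).
\]
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
Set $q=M+r$. Choose an integer $\ell$ so large that $\nu=\ell-r-\lceil M\Gamma'/\eta\rceil$ satisfies
\begin{equation}\label{eq:ell}
r\nu>(r-1)(\ell+q+1).
\end{equation}

\smallskip
\emph{Step 1. Polynomials of bounded degree.}
Lift $\Phi$ to a matrix of degree at most $\kappa$ over $\cO$. Define $V_{m,n}$ on $\C^M\times\C^r$ by the same formula as $V_m$, using $F_n$ and $\Phi_n$. This function is psh. Let $v_{m,n}$ be its maximum on the unit polydisk, attained at $w_{m,n}$. The function $V_{m,n}$ has order $\kappa$ in $z$ and is logarithmically homogeneous in $\zeta$. By~\eqref{eq:growth},
\begin{equation}\label{eq:Vgrowth}
V_{m,n}(z,\zeta)\le v_{m,n}+\kappa\log^+\|z\|+\log^+\|\zeta\| .
\end{equation}
The Mahler measure of a linear form is at least its largest coefficient. Averaging over $\zeta$ in the unit torus thus gives $v_{m,n}\ge\sup_\Delta\Lambda^m\log\|\Phi_n^{(m)}\|$. By Lemma~\ref{lem:CLN}, Proposition~\ref{prop:int} and~\eqref{eq:L},
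\begin{equation}\label{eq:Vmax}
\lim_\om\e_nv_{m,n}\ge I(\Phi^{(m)})-c_0\kappa\ge mL-O(1).
\end{equation}

Let $\sigma_{m,n}$ be given by Theorem~\ref{thm:OT} for $\psi=\ell\,(V_{m,n}-v_{m,n})$ and $w_0=w_{m,n}$. The mean value inequality on polydisks of radius $1$ and~\eqref{eq:Vgrowth} give
\[
|\sigma_{m,n}(z,\zeta)|\le C\,(1+\|z\|)^{\kappa\ell+q+1}(1+\|\zeta\|)^{\ell+q+1},
\]
with $C$ independent of $m$ and $n$. So $\sigma_{m,n}$ is a polynomial of degree at most $\kappa\ell+q+1$ in $z$ and at most $\ell+q+1$ in $\zeta$, and its coefficients are uniformly bounded. Let $\mathcal P$ be the finite-dimensional $K$-vector space of polynomials satisfying these degree bounds. For each $m$, the sequence $(\sigma_{m,n})_n$ reduces to an element $\sigma_m\in\mathcal P$. Since $\sigma_{m,n}(w_{m,n})=1$, the norm of $\sigma_m$ is bounded below independently of $m$.

\smallskip
\emph{Step 2. Vanishing along slow pairs.}
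Let $(x,\xi)$ be $\theta$-slow, and lift it to a sequence $(x_n,\xi_n)$. Let $\Pi_{m,n}$ be the closed polydisk centered at $(x_n,\xi_n)$ with radii $\rho_1=e^{-\Gamma'm/\e_n}$ in $z$ and $\rho_2=e^{-\eta m/\e_n}$ in $\zeta$. Apply Lemma~\ref{lem:free} to points where $V_{m,n}$ is maximal on $\Pi_{m,n}$. Lemma~\ref{lem:stab} and~\eqref{eq:Vmax} then give
\[
\lim_\om\e_n\sup_{\Pi_{m,n}}(V_{m,n}-v_{m,n})\le-\eta m+o(m).
\]
For any multi-index $\alpha$, we have Cauchy's inequality
\[
|\partial_\zeta^\alpha\sigma_{m,n}(x_n,\xi_n)|^2\le C_\alpha\,\rho_1^{-2M}\rho_2^{-2r-2|\alpha|}\int_{\Pi_{m,n}}|\sigma_{m,n}|^2\,d\mathrm{vol}.
\]
We bound the integral by Theorem~\ref{thm:OT}. The factor $(1+|w-w_{m,n}|^2)^{q+1}$ is at most $e^{O(1)/\e_n}$ on $\Pi_{m,n}$, uniformly in $m$. Taking $\om$-limits, we get in $K$
\[
\log|\partial_\zeta^\alpha\sigma_m(x,\xi)|\le m\big(M\Gamma'+(r+|\alpha|-\ell)\eta\big)+o(m).
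\]
The right side tends to $-\infty$ when $|\alpha|<\nu$.

Consider the linear forms $\sigma\mapsto\partial^\alpha_\zeta\sigma(x,\xi)$ on $\mathcal P$, where $|\alpha|<\nu$ and $(x,\xi)$ is $\theta$-slow. Each of them tends to $0$ along the sequence $\sigma_m$. If they spanned the dual of $\mathcal P$, then $\sigma_m$ would tend to $0$. Hence they all vanish on some non-zero $\sigma\in\mathcal P$.

\smallskip
\emph{Step 3. From $\sigma$ to a linear equation.}
Let $Z$ be the closed subvariety of pairs $(z,\zeta)$ such that $\partial_\zeta^\alpha\sigma(z,t\zeta)=0$ for all $t$ and all $|\alpha|<\nu$. Slowness is unchanged when $\xi$ is multiplied by a non-zero scalar, so $Z$ contains all $\theta$-slow pairs.

Consider the fiber of $Z$ over an algebraic closure of $K(z)$, and suppose that it contains a basis. In the corresponding coordinates, every monomial $\zeta^\gamma$ of $\sigma$ satisfies $|\gamma|-\gamma_i\ge\nu$ for each $i$. Summing over $i$ gives $(r-1)|\gamma|\ge r\nu$, which contradicts~\eqref{eq:ell}. So this fiber spans a proper subspace, which is Galois invariant and hence defined over $K(z)$. We obtain a non-zero $s\in K[z]^r$ such that $\zeta\,s(z)$ vanishes on the generic fiber of $Z$. By the Nullstellensatz, it vanishes on all of $Z$ once $s$ is multiplied by a suitable non-zero polynomial in $z$.
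\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Choose $c\ge2$ so large that the following two properties hold.
\begin{itemize}
\item[(a)] If $y\in\B$ and $\jmath(y)>0$, then $F$ is injective on the closed ball of center $y$ and radius $\jmath(y)/c$. Every $z$ with $\|z-F(y)\|\le\jmath(y)^2/c^2$ has a preimage $y'$ with $\|y'-y\|\le c\,\|z-F(y)\|/\jmath(y)$.
\item[(b)] For all $m$, the map $(u_1,\dots,u_m)\mapsto\Phi(u_1)\cdots\Phi(u_m)$ is bounded by $c^m$ and is $c^m$-Lipschitz on $\B^m$.
\end{itemize}
Property (a) is the inverse function theorem over the complete field $K$. Indeed $\|DF(y)^{-1}\|=O(1/\jmath(y))$, and $F$ is polynomial.

Set $\Gamma'=3\Gamma+2\log c+|\theta|+1$ and $\delta_m=c^me^{(\Gamma-\Gamma')m}$. For $m\ge2$, we have
\[
\delta_m\le c^{-2}e^{-2\Gamma m},\qquad2\delta_m<c^{-1}e^{-\Gamma m},\qquad c^m\delta_m\le e^{\theta m}.
\]
Fix $\delta>0$, and take $(z,\zeta)$ as in the statement. Call a backward orbit of $x$ \emph{good} if it satisfies~\eqref{eq:slow}. A good orbit has multiplicity one, and $\jmath(y_i)\ge e^{-\Gamma m}$ for each $i$. Applying (a) $m$ times, we obtain a backward orbit $(y_i')$ of $z$ in $\B$ with
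\[
\|y_i'-y_i\|\le\frac{c^ie^{-\Gamma'm}}{\jmath(y_1)\cdots\jmath(y_i)}\le\delta_m .
\]
If two good orbits first differ at step $i$, then by (a) their $i$-th points are at distance more than $\jmath(y_i)/c>2\delta_m$. Hence distinct good orbits give distinct points $y_m'$. For these points, (b) and~\eqref{eq:slow} give
\begin{align*}
\|\zeta\,\Phi^{(m)}(y_m')\|&\le\|\xi\,\Phi^{(m)}(y_m)\|+r\,e^{-\eta m}\|\Phi^{(m)}(y_m)\|+r\,\|\zeta\|\,c^m\delta_m\\
&=O\big(e^{m(\theta+\delta)}\big).
\end{align*}
The remaining preimages of $z$ form a proportion $o(1)$, and for them $\|\zeta\,\Phi^{(m)}\|=O(c^m)$. So $V_m(z,\zeta)\le m(\theta+\delta)+o(m)$ uniformly in $(z,\zeta)$, and $\delta$ is arbitrary.
\end{proof}

\subsection{A lower bound for the complex exponents}\label{sec:FK}

\begin{prop}\label{prop:FK}
Let $\Phi$ be an $r\times r$ matrix over $\cO[z]$ with $\det\bar\Phi\ne0$. Then $\bar\Phi$ has an invariant subspace $U\ne K(z)^r$ such that
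\[
L(K(z)^r/U)\le\lim_\om\e_nL(\Phi_n).
\]
\end{prop}

\begin{proof}
Denote the right side by $\theta$.

\smallskip
\emph{Step 1. Covectors of exponent at most $\theta$.}
We apply \S\ref{sec:loeb} to $\Omega_n=\supp\mu_n\times\P^{r-1}(\C)$. Let $x^1,\dots,x^D$ be a Borel enumeration of the preimages of $x$, and put
\[
\tau_{i,n}(x,[\xi])=\big(x^i,[\xi\,\Phi_n(x^i)]\big).
\]
When $\xi\,\Phi_n(x^i)=0$ we leave $[\xi]$ unchanged; this only concerns a $\mu_n$-negligible set of points $x$. Choose $m_n\ge n$ such that
\[
\frac1{m_n}\int\log\big(r\|\Phi_n^{(m_n)}\|\big)\,d\mu_n\le L(\Phi_n)+\frac1n .
\]
Fix any $[\xi_0]$. Let $\lambda_n$ be the mean of the images of $\mu_n\otimes\delta_{[\xi_0]}$ under the powers $0,\dots,m_n-1$ of the operator $D^{-1}\sum_i(\tau_{i,n})_*$. Its first marginal is $\mu_n$, and it is invariant up to $2/m_n$ in total variation.

Consider the increment $\e_n\log(\|\xi\,\Phi_n(x^i)\|/\|\xi\|)$, with $i$ uniform. By telescoping, its mean under $\lambda_n$ is at most $\e_nL(\Phi_n)+1/n$. Its absolute value is at most $O(1)+\e_n|\log|\det\Phi_n(x^i)||$, so it is uniformly integrable by Proposition~\ref{prop:int}.

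In the limit, each $p\in\Omega$ determines a pair $(x,[\xi])$ over $K$, and almost surely $\tau_ip$ determines $(x^i,[\xi\,\bar\Phi(x^i)])$. By Birkhoff's theorem and Lemma~\ref{lem:erg}, the limit
\[
\vartheta(p)=\lim_m\frac1m\log\|\xi\,\bar\Phi^{(m)}(y_m)\|
\]
exists almost surely and depends only on $p$. It satisfies $\vartheta\circ\tau_i=\vartheta$ and $\int\vartheta\,d\lambda\le\theta$. So $\cS=\{\vartheta\le\theta\}$ has positive measure, and $\tau_ip\in\cS$ for almost every $p\in\cS$.

\smallskip
\emph{Step 2. The subspace $U$.}
Let $\mathcal U$ be the set of $s\in K[z]^r$ such that $\xi\,s(x)=0$ almost everywhere on $\cS$, and let $U$ be its span over $K(z)$. If $U=K(z)^r$, then $\mathcal U$ contains the columns of a matrix with non-zero determinant. This determinant vanishes at $x$ almost everywhere on $\cS$, which is impossible. So $U\ne K(z)^r$.

Take $s\in\mathcal U$. For almost every $p\in\cS$ and all $i$, we have $\tau_ip\in\cS$, and so by~\eqref{eq:cartier}
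\[
0=\xi\,\bar\Phi(x^i)\,s(x^i)=\sum_lb_l(x^i)\ \xi\,(C_ls)(x).
\]
Almost surely the points $x^i$ are distinct. The matrix $(b_l(x^i))$ is then invertible, because $(b_l)$ is a basis of $K[z]/(F-x)$. Hence $C_ls\in\mathcal U$ for all $l$, and $U$ is invariant by Lemma~\ref{lem:cartier}.

\smallskip
\emph{Step 3. The exponent of the quotient.}
Choose a polynomial frame $Q=(Q_1\mid Q_2)$ such that the columns of $Q_1$ lie in $\mathcal U$ and form a basis of $U$. Let $\Psi$ be the lower right block of $(Q\circ F)^{-1}\bar\Phi\,Q$, so that $L(\Psi)=L(K(z)^r/U)$. For almost every $p\in\cS$, we have $\xi\,Q(x)=(0,\xi')$ with $\xi'\ne0$, and
\[
\big(0,\ \xi'\,\Psi^{(m)}(y_m)\big)=\xi\,\bar\Phi^{(m)}(y_m)\,Q(y_m).
\]
As $Q$ is bounded on $\B$, we get $\limsup\frac1m\log\|\xi'\,\Psi^{(m)}(y_m)\|\le\theta$ almost surely. Choose a non-zero polynomial $h$ such that $h\Psi$ is polynomial. Apply Lemma~\ref{lem:erg} to $h$, $h\Psi$ and $\det DF$. By Fubini's theorem, the pair $(x,\xi')$ is $(\theta+I(h))$-slow for $h\Psi$, for almost every $p\in\cS$.

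Suppose that $L(\Psi)>\theta$. Then $L(h\Psi)>\theta+I(h)$, and Proposition~\ref{prop:alg} provides a non-zero $s'$ with $\xi's'(x)=0$ almost everywhere on $\cS$. This means that $Q_2s'\in\mathcal U$. But $Q_2s'\notin U$, a contradiction.
\end{proof}

\section{Changing the lattice}\label{sec:lattice}

Let $\cR$ be the ring of fractions $g/h$ with $g,h\in\cO[z]$ and $\bar h\ne0$. This is the Gauss extension of the valuation ring $\cO$. It is a valuation ring with residue field $K(z)$, and it is preserved by composition with $F$.

\begin{prop}\label{prop:ribet}
Let $\Phi$ be an $r\times r$ matrix over $\cO[z]$ with $\det\bar\Phi\ne0$. There exist $1\le r'\le r$, an $r\times r'$ matrix $B$ over $\cO[z]$ of rank $r'$, and $\Phi'\in\GL_{r'}(\cR)$ such that
\begin{equation}\label{eq:gauge}
\Phi\,B=(B\circ F)\,\Phi',
\end{equation}
and such that $L(K(z)^{r'}/U')\ge L(\bar\Phi)$ for every invariant subspace $U'\ne K(z)^{r'}$ of $\bar\Phi'$.
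\end{prop}

The reduction $\bar B$ may have rank less than $r'$. This is what allows $\bar\Phi'$ to have fewer quotients than $\bar\Phi$.

\begin{proof}
Apply Lemma~\ref{lem:max} to a maximal chain of invariant subspaces of $\bar\Phi$. We find invariant subspaces $U_2\subsetneq U_1$, with none strictly between them, such that $L(U_1/U_2)=L(\bar\Phi)$.

\smallskip
\emph{Step 1. A finite algebra of operators.}
By Lemma~\ref{lem:free}, formula~\eqref{eq:cartier} defines operators $C_i$ on $\cO[z]^r$ which lift those of $\bar\Phi$. Let $\kappa$ be the degree of $\Phi$, and $\beta=\max\deg b_i$. Choose $t\ge\kappa+\beta$ so large that $U_1\setminus U_2$ contains a polynomial vector of degree at most $t$. Let $W\subset\cO[z]^r$ be the finite free $\cO$-module of vectors of degree at most $t$, and $\bar W=W/\mm W$.

For each monomial $h$ of degree at most $\beta$, the operator $s\mapsto C_i(hs)$ preserves $W$, since $(\kappa+\beta+t)/d\le t$. Let $\cA$ be the unital $\cO$-algebra generated by these operators. Their matrices have entries in a finitely generated, hence Noetherian, subring of $\cO$. So $\cA$ is a finitely generated $\cO$-module, and $\bar\cA=\cA/\mm\cA$ is a finite-dimensional $K$-algebra.

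Non-zero idempotents of $\bar\cA$ lift to $\cA$, because $\cO$ is Henselian. Explicitly, let $a\in\cA$ be any lift. Its characteristic polynomial on $W$ splits over $\cO$. Write it as $g_0g_1$, where $g_1$ collects the roots congruent to $1$ modulo $\mm$. Then $u_0g_0+u_1g_1=1$ for some $u_0,u_1\in\cO[T]$, and $(u_0g_0)(a)$ is an idempotent lift.

We record one more property. For any $h\in\cO[z]$, write $hb_l=\sum_ib_i\,(h_{il}\circ F)$. Then
\[
C_i(hs)=\sum_lh_{il}\,C_ls,\qquad\deg h_{il}\le(\deg h+\beta)/d .
\]
This degree is less than $\deg h$ if $\deg h>\beta$, and is at most $\beta$ otherwise. Hence for every $\cA$-submodule $\cN\subset W$:
\begin{itemize}
\item[$(*)$] the module $\cO[z]\cN$ is stable under the $C_i$, and if $u\in\cO[z]\cN$, then $C_{i_1}\cdots C_{i_j}u\in\cN$ for all large $j$ and all $i_1,\dots,i_j$.
\end{itemize}

\smallskip
\emph{Step 2. A module with a simple top.}
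By Lemma~\ref{lem:cartier}, $U_1\cap\bar W$ and $U_2\cap\bar W$ are $\bar\cA$-modules. Let $Y\subset U_1\cap\bar W$ be a submodule which is minimal among those not contained in $U_2$. Then $Y/(Y\cap U_2)$ is simple.

The unit of $\bar\cA$ is a sum of primitive idempotents. So there exist a primitive idempotent $\bar\id$ and $\bar w\in Y\setminus U_2$ with $\bar\id\bar w=\bar w$. Lift them to an idempotent $\id\in\cA$ and to $w\in W$ with $\id w=w$, and set $\cN=\cA w$. By minimality, the image of $\cN$ in $\bar W$ is $Y$. Hence
\[
\cN_0=\{u\in\cN\mid\bar u\in U_2\}
\]
is a maximal submodule of $\cN$, and it contains $\mm\cN$. On the other hand, $\cN/\mm\cN$ is a quotient of the indecomposable projective module $\bar\cA\bar\id$, which has a unique maximal submodule. We conclude:
\begin{itemize}
\item[$(**)$] every proper $\cA$-submodule of $\cN$ containing $\mm\cN$ lies in $\cN_0$.
\end{itemize}

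\smallskip
\emph{Step 3. The new cocycle.}
The module $\cR\cN\subset\cR^r$ is finitely generated and torsion free over a valuation ring. It is thus free, and by Nakayama's lemma it has a basis made of elements of $\cN$. Let $B$ be the matrix with these columns, and $r'$ their number. Each column $s$ satisfies $\Phi s=\sum b_i\,(C_is)\circ F$ with $C_is\in\cN$. Therefore~\eqref{eq:gauge} holds for some matrix $\Phi'$ over $\cR$.

Write $\wedge^{r'}B=a\,v$, where $a\in\cO\setminus\{0\}$ and $v$ is a vector over $\cO[z]$ with $\bar v\ne0$. Then $(\wedge^{r'}\Phi)\,v=\det\Phi'\cdot(v\circ F)$. The left side has non-zero reduction, so $\det\bar\Phi'\ne0$ and $\Phi'\in\GL_{r'}(\cR)$.

Let $C_i'$ be the Cartier operators of $\bar\Phi'$. For $u=Bv\in\cR\cN$, put $\varpi(u)=\bar v\in K(z)^{r'}$. Then $\bar B\varpi(u)=\bar u$, and $\varpi(\cN)$ spans $K(z)^{r'}$. If $u=Bv$ lies in $\cO[z]\cN$ and $C_iu=Bv_i$, then~\eqref{eq:cartier} and~\eqref{eq:gauge} give $\Phi'v=\sum b_i\,(v_i\circ F)$. The same two formulas, reduced modulo $\mm$, apply to $\bar B$. Hence
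\begin{equation}\label{eq:inter}
\varpi\,C_i=C_i'\,\varpi\ \text{ on }\cO[z]\cN,\qquad\bar B\,C_i'=C_i\,\bar B\ \text{ on }K(z)^{r'} .
\end{equation}
The image of $\bar B$ is the span of $Y$. It is invariant, contained in $U_1$ and not in $U_2$, so it maps onto $U_1/U_2$. Therefore $U_0'=\bar B^{-1}(U_2)$ is invariant, and $\bar B$ identifies the cocycles induced on $K(z)^{r'}/U_0'$ and on $U_1/U_2$. In particular $L(K(z)^{r'}/U_0')=L(\bar\Phi)$.

\smallskip
\emph{Step 4. Every proper invariant subspace $U'$ lies in $U_0'$.}
By~\eqref{eq:inter} and Lemma~\ref{lem:cartier}, the set $\{u\in\cN\mid\varpi(u)\in U'\}$ is an $\cA$-submodule. It contains $\mm\cN$, and it is proper because $\varpi(\cN)$ spans $K(z)^{r'}$. By $(**)$ it lies in $\cN_0$.

Take $v\in U'$. After multiplying it by a non-zero polynomial, we may write $v=\varpi(u)$ with $u\in\cO[z]\cN$. For large $j$, each element $u'=C_{i_1}\cdots C_{i_j}u$ lies in $\cN$ by $(*)$, and $\varpi(u')=C'_{i_1}\cdots C'_{i_j}v$ lies in $U'$. So $u'\in\cN_0$, that is, $C'_{i_1}\cdots C'_{i_j}v\in U_0'$. Applying the last claim of Lemma~\ref{lem:cartier} $j$ times gives $v\in U_0'$.

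Thus $K(z)^{r'}/U_0'$ is a quotient of $K(z)^{r'}/U'$, and Lemma~\ref{lem:max} concludes the proof.
\end{proof}

\section{Convergence of Lyapunov exponents}\label{sec:end}

\subsection{The top exponent of a cocycle}

\begin{thm}\label{thm:top}
If $\Phi$ is a square matrix over $\cO[z]$ with $\det\bar\Phi\ne0$, then $\lim_\om\e_nL(\Phi_n)=L(\bar\Phi)$.
\end{thm}

\begin{proof}
For every $m$, Proposition~\ref{prop:int} gives $m\lim_\om\e_nL(\Phi_n)\le I(\bar\Phi^{(m)})+\log r$. Hence $\lim_\om\e_nL(\Phi_n)\le L(\bar\Phi)$.

Conversely, let $B$ and $\Phi'$ be given by Proposition~\ref{prop:ribet}. For $\om$-almost all $n$, the matrix $B_n$ has a left inverse $B_n^+$ over $\C(z)$, and~\eqref{eq:gauge} gives
\[
(\Phi_n')^{(m)}=(B_n^+\circ F_n^m)\,\Phi_n^{(m)}\,B_n .
\]
The functions $\log\|B_n\|$ and $\log\|B_n^+\|$ are $\mu_n$-integrable, so $L(\Phi_n')\le L(\Phi_n)$.

Choose $h\in\cO[z]$ with $\bar h\ne0$ such that $h\Phi'$ is polynomial, and apply Proposition~\ref{prop:FK} to $h\Phi'$. Multiplication by $h$ does not change the invariant subspaces, and it adds $I(\bar h)$ to both sides of the inequality. We obtain a proper invariant subspace $U'$ of $\bar\Phi'$ such that
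\[
L(\bar\Phi)\le L(K(z)^{r'}/U')\le\lim_\om\e_nL(\Phi_n')\le\lim_\om\e_nL(\Phi_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
The continuity of the measures is Proposition~\ref{prop:meas}. Since $\mu_n$ projects to $\mu_{f_n}$, we have $L(f_n,P_n/h_n)=L(P_n)-L(h_n)$. By~\eqref{eq:ident}, we have $L(f_\om,P_\om/h_\om)=L(\bar P)-L(\bar h)$. It remains to apply Theorem~\ref{thm:top} to $P$ and to $h$.
\end{proof}

\subsection{The derivative cocycle}

\begin{proof}[Proof of Theorem~\ref{thm:main} (3) and (4)]
Let $f$ be as in Theorem~\ref{thm:cocycle}. In the chart $\{z_0\ne0\}$, we have $Df=P/F_0^2$ with
\[
P_{ij}=z_0\,(F_0\,\partial_jF_i-F_i\,\partial_jF_0),\qquad1\le i,j\le N .
\]
Over each $\sH(\om)$ the map $f_\om$ is finite and the characteristic is $0$, so $F_0\det P\ne0$. Theorem~\ref{thm:cocycle} thus applies to each $\wedge^iDf$. Taking differences, we get
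\begin{equation}\label{eq:final}
\lim_\om\e_n\chi_i(f_n)=\chi_i(f_\om).
\end{equation}
Together with the first part of Theorem~\ref{thm:cocycle}, this proves (3) and (4).
\end{proof}

Note that~\eqref{eq:final} holds for any $\e\in(0,1]^\N$ and any $f$ as in Theorem~\ref{thm:cocycle}.

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
Suppose $f_n\to g$ in $\End_d(\C)$, and take $\e_n=1$. For every non-principal $\om$, we have $K=\C$ and $f_\om=g$. So $\lim_\om\chi_i(f_n)=\chi_i(g)$ for every such $\om$, which means that $\chi_i(f_n)\to\chi_i(g)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mero}]
Take any sequence $t_n\to0$ with $0<|t_n|\le e^{-1}$, and put $\e_n=1/\log|t_n|^{-1}$. The maps $f_{t_n}$ define an endomorphism over $A^\e$. Evaluation at $(t_n)$ embeds the field of meromorphic germs isometrically into $K$, and this embedding extends to $\C((t))$. The map $f_\om$ is the base change of $f_{\mathrm{na}}$, and $\mu_{f_\om}$ projects to $\mu_{f_{\mathrm{na}}}$. So the two maps have the same exponents, and~\eqref{eq:final} gives the formula. Non-negativity follows from the bound of Briend and Duval.
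\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unif}]
Write $a_m(f)=\int\log\|\wedge^iDf^m\|_{\mathrm{FS}}\,d\mu_f$. This sequence is subadditive. A tangent vector with coordinates $u$ in the chart $\{z_0\ne0\}$ has Fubini--Study length between $C^{-1}(|z_0|/\|z\|)^2\|u\|$ and $C\|u\|$. Since $\mu_f$ is invariant, we obtain
\begin{equation}\label{eq:FS}
\Big|a_m(f)-\int\log\|(\wedge^iDf)^{(m)}\|\,d\mu_f\Big|\le C'\Big(1+\int\log\frac{\|z\|}{|z_0|}\,d\mu_f\Big),
\end{equation}
with $C'$ independent of $f$ and $m$. Hence $a_m(f)/m$ converges to its infimum $L(f,\wedge^iDf)$, and the left inequality follows.

Suppose that the right inequality fails for every $m$. For each $n$, pick $f_n$ violating it with $m=n!$, and put $\e_n=\varrho(f_n)^{-1}$. Then $(f_n)$ defines an endomorphism over $A^\e$. For $n\ge m$, we have $a_m/m\ge a_{n!}/n!$. So~\eqref{eq:final} gives, for every $m$,
\[
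\frac1m\lim_\om\e_na_m(f_n)\ge L(f_\om,\wedge^iDf_\om)+\delta .
\]
By~\eqref{eq:FS}, \eqref{eq:ident} and Proposition~\ref{prop:int}, the left side tends to $L(f_\om,\wedge^iDf_\om)$ as $m\to\infty$. This is a contradiction.
\end{proof}

\end{document}
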